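\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\title[Self-similar solutions of the Ricci iteration]{Self-similar solutions of the Ricci iteration on degenerations of Fano manifolds}
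\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ricci iteration on Fano manifolds with no stability assumption. We prove that every Fano manifold degenerates to a $\Q$-Fano variety on which $\Ric(\omega)=g^\ast\omega$ is solvable for some automorphism $g$. The analogous statement holds for every time step $\tau\geq1$ for which the iteration is defined. For $\tau>1$ we also prove Perelman's bound for the Ricci potential, with a constant that eventually depends only on the dimension and on $\tau$, and deduce that the iteration subconverges to $\Q$-Fano varieties. The bound applies to the coupled Ricci iteration with two proportional classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Fano manifold of dimension $n\geq2$. Rubinstein's {\it time $\tau$ Ricci iteration} \cite{Rub08} is the sequence of K\"ahler metrics $\omega_k\in2\pi c_1(X)$ defined by
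\begin{equation}\label{RI}
\Ric(\omega_{k+1})=\lambda\omega_{k+1}+(1-\lambda)\omega_k,\qquad\lambda:=1-\frac1\tau .
\end{equation}
It is the backward Euler scheme for the K\"ahler-Ricci flow. The basic case $\tau=1$, studied also by Keller \cite{Kel09}, reads $\Ric(\omega_{k+1})=\omega_k$. For $\tau\geq1$ the iteration is defined exactly when $\lambda<R(X):=\min\{\delta(X),1\}$, where $\delta$ is the stability threshold. In particular it is always defined for $\tau=1$. Takahashi \cite{Tak19} introduced a {\it coupled Ricci iteration} of the same kind for the coupled K\"ahler-Einstein equations of \cite{HN19}.

If $X$ is K\"ahler-Einstein, then \eqref{RI} converges modulo automorphisms by Darvas-Rubinstein \cite{DR19}; see \cite{Rub08,BBEGZ19} for earlier results. The convergence theorem of \cite{Tak19} on Fano manifolds likewise assumes that a solution exists. The theory of the flow needs no such assumption. Perelman bounded the Ricci potential and the diameter on every Fano manifold \cite{ST08}. By the solution of the Hamilton-Tian conjecture \cite{Bam18,CW20,CSW18}, every Fano manifold degenerates to a $\Q$-Fano variety carrying a self-similar solution of the flow. We look for the discrete counterparts of these two facts.

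A solution of \eqref{RI} is {\it self-similar} if $\omega_k=(g^{-k})^\ast\omega$ for an automorphism $g$. This means that
\begin{equation}\label{SS}
\Ric(\omega)=\lambda\omega+(1-\lambda)g^\ast\omega .
\end{equation}
Unlike the K\"ahler-Ricci soliton equation, \eqref{SS} is non-local. We know neither a functional of which it is the Euler-Lagrange equation nor a cohomological formula for $g$. Nevertheless it can always be solved after a degeneration. Here a {\it $\Q$-Fano degeneration} of $X$ is a $\Q$-Fano fiber of a $\Q$-Gorenstein flat family over a smooth curve whose other fibers are isomorphic to $X$.

\begin{thm}\label{main}
Let $X$ be a Fano manifold and let $\tau\geq1$ satisfy $\lambda<R(X)$. Then there are a $\Q$-Fano degeneration $Y$ of $X$, an automorphism $g\in\Aut(Y)$ and a closed positive current $\omega\in2\pi c_1(Y)$ with continuous local potentials, such that $\omega$ is a smooth K\"ahler metric satisfying \eqref{SS} on $Y_{\reg}$. In particular, every Fano manifold degenerates to a solution of
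\[
\Ric(\omega)=g^\ast\omega .
\]
The solution is a limit, in the sense of Section \ref{LIM}, of metrics on $X$ with $\Ric\geq\lambda$ and diameter bounded in terms of $n$, $\tau$ and $R(X)$. It can be chosen K\"ahler-Einstein if and only if $X$ is K-semistable.
\end{thm}

For K-semistable $X$ this recovers the known existence of a K\"ahler-Einstein degeneration (see \cite{Li17}). The new case is the K-unstable one, where necessarily $g^\ast\omega\neq\omega$.

Next we turn to a priori estimates. Let $\rho(\omega)$ be the Ricci potential, determined by $\Ric(\omega)-\omega=\dd\rho$ and $\int_Xe^\rho\omega^n=\int_X\omega^n$.

\begin{thm}\label{Perelman}
Let $\tau>1$. There is a constant $C=C(n,\tau)$ such that the following hold for every Fano $n$-fold $X$ with $\lambda<R(X)$ and every initial metric $\omega_0$.
\begin{enumerate}
\item We have $\sup_X|\rho(\omega_k)|\leq C$ for all sufficiently large $k$.
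\item Outside an exceptional set of $\tau$, this holds for all $k\geq2$. The exceptional set depends only on $n$ and is finite in $[1+\ve,\infty)$ for each $\ve>0$.
\item Every subsequence of $(X,\omega_k)$ has a further subsequence whose Gromov-Hausdorff limit is homeomorphic to a $\Q$-Fano degeneration $Y$ of $X$, and whose K\"ahler forms converge smoothly on $Y_{\reg}$.
\end{enumerate}
\end{thm}

For $\tau>1$ the diameter is bounded by Myers' theorem, but this does not control the size of a step. Indeed the iterates might approach a variety on which \eqref{RI} ceases to be solvable. We rule this out using the discreteness of stability thresholds. The same proof covers the following case of the coupled iteration.

\begin{thm}\label{coupled}
Let $\Omega_1=2\pi tc_1(X)$ and $\Omega_2=2\pi(1-t)c_1(X)$ with $0<t<1$. Suppose that the coupled Ricci iteration
\[
\Ric(\omega_{\ell+1,1})=\omega_{\ell+1,1}+\omega_{\ell,2},\qquad\Ric(\omega_{\ell+1,2})=\omega_{\ell+1,1}+\omega_{\ell+1,2},\qquad\omega_{\ell,i}\in\Omega_i,
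\]
is defined, i.e.\ that $\max\{t,1-t\}<R(X)$. Then for all large $\ell$ the potentials of $\Ric(\omega_{\ell,i})-\omega_{\ell,1}-\omega_{\ell,2}$ have oscillation at most $C(n,t)$.
\end{thm}

The proof of Theorem \ref{main} is topological. We project the iteration to a space of Bergman metrics and compose it with a retraction onto a compact set. The retraction may move a metric very far, but it hardly moves the corresponding point of the Chow variety modulo the unitary group. Brouwer's theorem gives a fixed point, and the displacement caused by the retraction becomes the automorphism $g$ in the limit. The a priori estimate at the fixed point comes from an entropy inequality for a single step (Lemma \ref{step}).

These results do not amount to a full Hamilton-Tian theorem. We do not prove that the iteration converges to a solution of \eqref{SS}, nor that $(Y,\omega,g)$ is unique. We do not obtain Theorem \ref{Perelman} for $\tau=1$, and we bound neither the gradient of $\rho$ nor the scalar curvature.

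Section \ref{PRE} collects facts on twisted K\"ahler-Einstein metrics, the compactness theory that we take from \cite{DS14,LS22,Zha21}, and the retraction lemma. In Section \ref{ITE} we estimate one step of the iteration, and then treat self-similar solutions and the case $\tau>1$ in turn.

\section{Preliminaries}\label{PRE}

\subsection{Energy functionals and twisted K\"ahler-Einstein metrics}
We write metrics $\phi$ on $-K_X$ additively. Thus $\nu_\phi:=e^{-\phi}$ is a volume form and $\omega_\phi:=\dd\phi$ is its curvature. We call $\phi$ {\it normalized} if $\nu_\phi$ has mass one, and let $\cH$ be the set of smooth normalized $\phi$ with $\omega_\phi>0$. Put $V:=\int_X\omega_\phi^n$ and $\mu_\phi:=\omega_\phi^n/V$. Then $\rho(\omega_\phi)=\log(\nu_\phi/\mu_\phi)$. We write $\Delta=\Tr_\omega\dd$.

Define the Aubin-Mabuchi energy $E$, up to a constant, and the quantities $I$ and $m$ by
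\begin{gather*}
E(\chi)-E(\phi):=\frac1{(n+1)V}\sum_{j=0}^n\int_X(\chi-\phi)\,\omega_\chi^j\wedge\omega_\phi^{n-j},\\
I(\phi,\chi):=\int_X(\chi-\phi)(\mu_\phi-\mu_\chi),\qquad m(\phi,\chi):=\sup_X(\phi-\chi).
\end{gather*}
On $\cH$ the function $m$ is non-negative and satisfies the triangle inequality. Concavity of $E$, and the formula for $E$ applied to $\chi-\phi+m\geq0$, give
\begin{gather}
\int_X(\chi-\phi)\mu_\chi\leq E(\chi)-E(\phi),\label{conc}\\
\int_X\big(\chi-\phi+m(\phi,\chi)\big)\mu_\phi\leq(n+1)\big(E(\chi)-E(\phi)+m(\phi,\chi)\big).\label{mean}
\end{gather}
For normalized $\phi$ and $0<s<1$, the negative of the twisted Ding functional is
\[
G_s(\chi;\phi):=E(\chi)-E(\phi)+\frac1s\log\int_Xe^{-s(\chi-\phi)}\nu_\phi .
\]
It is non-decreasing in $s$ and at most $\osc(\chi-\phi)$.

We use the following known facts \cite{Yau78,Sze11,Ber15,BBJ21,CRZ19}. For $\phi\in\cH$ and $0\leq s<1$, the equation $\Ric(\omega_\psi)=s\omega_\psi+(1-s)\omega_\phi$ has a solution $\psi\in\cH$ if and only if $s<R(X)$. The solution is unique, and we denote it by $T_s\phi$. It is characterized by
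\begin{equation}\label{MA}
\mu_\psi=Z^{-1}e^{-s(\psi-\phi)}\nu_\phi,\qquad Z:=\int_Xe^{-s(\psi-\phi)}\nu_\phi ,
\end{equation}
and it maximizes $G_s(\cdot\,;\phi)$ when $s>0$. By the implicit function theorem it depends smoothly on $(s,\phi)$. The iteration \eqref{RI} is $\phi_{k+1}=T_\lambda\phi_k$.

All these functionals make sense for bounded psh metrics on a $\Q$-Fano variety $Y$. There we need the following consequence of known results.

\begin{lem}\label{sing}
Let $\phi$ be a bounded normalized psh metric on $-K_Y$ and let $0<s<1$.
\begin{enumerate}
\item If $\phi+u$ is bounded, psh and satisfies $\mu_{\phi+u}=e^{-su}\nu_\phi$, then it maximizes $G_s(\cdot\,;\phi)$, and $R(Y)\geq s$.
\item If $s<R(Y)$, there are $c,C>0$ with $G_s(\chi;\phi)\leq-cI(\phi,\chi)+C$ for all bounded psh $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Along a bounded geodesic $\chi_t$ the energy $E$ is affine. Berndtsson's theorem on $Y$ \cite[Appendix C]{BBEGZ19}, applied to $s\chi_t+(1-s)\phi$, shows that $G_s(\chi_t;\phi)$ is concave. Hence a critical point is a maximum, as in \cite[Section 4]{BBEGZ19}. So $-G_s$ has non-negative slope along every subgeodesic ray. By \cite[Theorem 1.5]{DZ24}, applied on a log resolution, $\delta(Y)$ is the supremum of the exponents $s$ with this property.

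(2) By monotonicity in $s$ we may assume that $s$ is rational. By \cite[Section 7]{BL22} there are $q$ and $\sigma\in H^0(Y,-qK_Y)$ such that $(Y,\frac{1-s}q\{\sigma=0\})$ is uniformly K-stable. The Ding functional of this pair is then coercive \cite{LTW22}, \cite[Section 6]{DZ24}. The claim follows since $|\sigma|^{-2/q}\geq c\,e^{-\phi}$.
\end{proof}

Finally, set
\[
\Sigma_n:=\{R(Y)\mid Y\text{ is a $\Q$-Fano $n$-fold with }(-K_Y)^n\geq1\}.
\]
Then
\begin{equation}\label{gap}
\Sigma_n\cap[\ve,1]\ \text{ is finite for every }\ve>0 .
\end{equation}
Indeed, these varieties form a bounded family once $R(Y)\geq\ve$, by \cite{Jia20} and the inequality $\alpha\geq\delta/(n+1)$ of \cite{BJ20}. Moreover $R$ is constructible in $\Q$-Gorenstein families \cite{BLX22}.

\subsection{Limits of metrics with non-negative Ricci curvature}\label{LIM}
Write $\Ent(\phi):=\int_X\log(\mu_\phi/\nu_\phi)\,\mu_\phi\geq0$. The use of Futaki's inequality to bound a diameter in the next lemma follows Zhang \cite{Zha21}.

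\begin{lem}\label{Ricci}
Let $\phi\in\cH$ have $\Ric(\omega_\phi)\geq0$ and diameter $D$. Then, with $C=C(n)$:
\begin{enumerate}
\item $\sup_X\rho(\omega_\phi)\leq C\log(2+D)$;
\item $D\leq C(1+\Ent(\phi))$;
\item $\sup_X(\chi-\phi)\leq\int_X(\chi-\phi)\mu_\phi+CD^2$ for all $\chi\in\cH$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\Delta\rho\geq-n$, so $\Delta e^\rho\geq-ne^\rho$. The mean value inequality \cite{SC02} and the Bishop-Gromov inequality give
\[
e^{\rho(x)}\leq\frac{C}{\mu_\phi(B(x,1))}\int_Xe^\rho\mu_\phi\leq C(1+D)^{2n}.
\]

(2) The measure $\nu_\phi$ satisfies Futaki's Poincar\'e inequality $\mathrm{Var}_{\nu_\phi}(v)\leq\int|\bar\partial v|^2\nu_\phi$ \cite{Fut88}. By \cite{GM83}, every $1$-Lipschitz function $v$ with $\nu_\phi$-mean $\bar v$ therefore satisfies $\int e^{c|v-\bar v|}\nu_\phi\leq C$, for universal $c,C>0$. Jensen's inequality gives
\[
c\int_X|v-\bar v|\,\mu_\phi\leq\Ent(\phi)+\log C .
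\]
Take $x,y$ at distance $D$ and put $v:=d(x,\cdot)$. Then $|v-\bar v|\geq D/4$ on one of the balls $B(x,D/4)$ and $B(y,D/4)$. Each of them has $\mu_\phi$-measure at least $4^{-2n}$.

(3) This is the lower bound for the Green function \cite{BM87}, applied to $\Delta(\chi-\phi)>-n$.
\end{proof}

Let $\cK(D)$ be the class of pairs $(X,\phi)$, where $X$ is a Fano $n$-fold and $\phi\in\cH$ has $\Ric(\omega_\phi)\geq0$ and diameter at most $D$. Volumes and Sobolev constants are uniformly controlled on $\cK(D)$. By \eqref{mean} and Lemma \ref{Ricci} (3), for $(X,\phi)\in\cK(D)$ and $\chi\in\cH$ we have
\begin{equation}\label{osc}
\osc(\chi-\phi)\leq(n+1)\big(E(\chi)-E(\phi)+m(\phi,\chi)\big)+C(n,D).
\end{equation}

Let $\Hilb_r(\phi)$ be the inner product $\int_X|\sigma|^2e^{-r\phi}\mu_\phi$ on $H^0(X,-rK_X)$. For an inner product $H$ with orthonormal basis $(\sigma_i)$, let $\FS_r(H)$ be the normalization of $\frac1r\log\sum|\sigma_i|^2$. We use the following form of the partial $C^0$-estimate, due to Liu-Sz\'ekelyhidi \cite[Theorems 1.1 and 1.2]{LS22}, who extend \cite{DS14}, and to Zhang \cite[Theorem 1.2]{Zha21}. There is $r_0=r_0(n,D)$ with these properties on $\cK(D)$.
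\begin{itemize}
\item[(P1)] The bundle $-r_0K_X$ is very ample. For every multiple $r$ of $r_0$, the Bergman kernel of $\Hilb_r(\phi)$ lies between $C^{-1}r^n$ and $Cr^n$, where $C=C(n,D)$. Hence
\[
|\FS_r(\Hilb_r\phi)-\phi|\leq C'(n,D)/r .
\]
\item[(P2)] For each such $r$, sections of unit norm have uniformly bounded gradient. So the Bergman kernels and the embeddings by orthonormal bases are uniformly Lipschitz.
\item[(P3)] Every sequence in $\cK(D)$ has a Gromov-Hausdorff convergent subsequence whose embeddings at level $r_0$ converge to a homeomorphism from the limit space onto a normal variety $Y\subset\PP^N$. The images converge to $Y$ as cycles.
\end{itemize}

To $(X,\phi)\in\cK(D)$ and an orthonormal basis $(\sigma_i)$ at level $r_0$ we attach four objects: the cycle $X\subset\PP^N$, the graph of the bounded function $b:=\phi-\frac1{r_0}\log\sum|\sigma_i|^2$, and the measures $\mu_\phi$ and $\nu_\phi$ on $\PP^N$. We topologize these data by convergence of cycles, Hausdorff convergence of graphs and weak convergence of measures. Their closure $\overline\cK(D)$ is compact and metrizable. Functions on varying subvarieties are said to {\it converge uniformly} if their graphs converge to the graph of a continuous function.

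\begin{prop}\label{compact}
Every point of $\overline\cK(D)$ is the datum of a pair $(Y,\phi)$. Here $Y$ is a $\Q$-Fano variety embedded by a basis of $H^0(Y,-r_0K_Y)$, and $\phi$ is a continuous normalized psh metric on $-K_Y$ with $\omega_\phi\geq c\,\omega_{\FS}$ for some $c>0$.

Suppose that $(X_j,\phi_j)\in\cK(D)$ converges to $(Y,\phi)$. Then $Y$ is the flat limit of the $X_j$. For each multiple $r$ of $r_0$, after passing to a subsequence, the embeddings by $\Hilb_r(\phi_j)$-orthonormal bases converge uniformly to an embedding of $Y$ by a basis of $H^0(Y,-rK_Y)$. The functions $\phi_j-\FS_r(\Hilb_r\phi_j)$ converge uniformly as well.
\end{prop}

\begin{proof}
By (P2) and (P3), $b_j$ converges uniformly to a continuous function $b$ on a normal variety $Y$. Near a point of $Y_{\reg}$ the $X_j$ are graphs converging smoothly to $Y$. By (P2) we have $\omega_{\phi_j}\geq c\,\omega_{\FS}$, so the current $r_0^{-1}\omega_{\FS}+\dd b$ satisfies the same inequality.

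By Bedford-Taylor theory, $\mu_{\phi_j}$ converges on $Y_{\reg}$ to the normalized Monge-Amp\`ere measure $\mu$ of this current. Since $b$ is bounded, $\mu(Y_{\reg})=1$, so $\mu_{\phi_j}\to\mu$ on $\PP^N$. Lemma \ref{Ricci} (1) gives $\nu_{\phi_j}\leq C\mu_{\phi_j}$. Hence $\nu:=\lim\nu_{\phi_j}$ is also carried by $Y_{\reg}$.

The isomorphism $\cO(1)\simeq-r_0K_{X_j}$ is a nowhere vanishing section $\theta_j$ of $\cO(1)+r_0K_{X_j}$, and $\nu_{\phi_j}=e^{-b_j}|\theta_j|^{2/r_0}$. These measures have mass one, so $\theta_j$ subconverges on $Y_{\reg}$ to a holomorphic section $\theta$. We have $\nu=e^{-b}|\theta|^{2/r_0}$, so $\theta\neq0$. By Hurwitz's theorem $\theta$ has no zeros. Thus $-r_0K_Y\simeq\cO_Y(1)$, and $Y$ is klt because $\nu$ has finite mass. This defines $\phi$, with $\mu=\mu_\phi$ and $\nu=\nu_\phi$.

Any limit of the $X_j$ in the Hilbert scheme is generically reduced and has normal support $Y$. It therefore equals $Y$, by Hironaka's lemma \cite[III.9.11]{Har77} applied along a curve. Kawamata-Viehweg vanishing then gives $h^0(Y,-rK_Y)=h^0(X_j,-rK_{X_j})$.

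Orthonormal bases at level $r$ are uniformly bounded, so they subconverge on $Y_{\reg}$ to holomorphic sections. These extend to $Y$ by normality and remain orthonormal. Hence they form a basis. The uniform convergence follows from (P2) and (P3).
\end{proof}

If all the $X_j$ equal $X$, then $Y$ lies in the closure of the projective orbit of $X$. A curve in this closure exhibits $Y$ as a $\Q$-Fano degeneration of $X$. The family is $\Q$-Gorenstein because its fibers are normal and irreducible and $\cO(1)$ restricts to $-r_0K$ on them.

The next lemma produces automorphisms in the limit.

\begin{lem}\label{linear}
Let $Y_j,Y_j'\subset\PP^N$ converge as cycles to irreducible varieties $Y,Y'$ that lie in no hyperplane. Let $A_j\in\mathrm{GL}_{N+1}$ map $Y_j$ onto $Y_j'$, and put $h_j(x):=\log(|A_jx|^2/|x|^2)$. Let $\beta_j$ be probability measures on $Y_j$ converging weakly to a measure that vanishes on hyperplanes. Suppose that for some $C,r>0$,
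\[
h_j\geq-C\ \text{ on }Y_j,\qquad\int e^{-h_j/r}\beta_j\geq C^{-1}.
\]
Then a subsequence of $A_j$ converges to an invertible matrix mapping $Y$ onto $Y'$.
\end{lem}

\begin{proof}
Suppose $\|A_j\|\to\infty$. After passing to a subsequence, $A_j/\|A_j\|\to A_\infty\neq0$. Then $e^{-h_j/r}$ is bounded on $Y_j$ and tends to zero locally uniformly off $\PP(\ker A_\infty)$. This contradicts the second hypothesis, so $A_j$ is bounded.

The first hypothesis gives $|A_j^{-1}y|\leq C'|y|$ on the cone over $Y'_j$. These cones contain bases converging to a basis, so $A_j^{-1}$ is bounded too.
\end{proof}

\subsection{A retraction lemma}
Here {\it definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. Composing with small retractions is a classical device in fixed point theory. We need one that respects a given function.

\begin{lem}\label{retract}
Let $\cB\subset\R^d$ be a closed definable set. Let $W\colon\cB\to\R$ and $p\colon\cB\to\R^e$ be continuous and definable. Assume that $W$ has compact sublevel sets and that $p$ is bounded. Then for every $\eta>0$ there is a continuous map $\kappa\colon\cB\to\cB$ with relatively compact image such that
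\[
W\circ\kappa\leq W,\qquad|p\circ\kappa-p|\leq\eta .
\]
\end{lem}

\begin{proof}
Let $P$ be the closure of the image of the map $x\mapsto\big(x/(1+|x|),p(x),e^{-W(x)}\big)$, and let $h\geq0$ be the last coordinate. The set $P$ is compact and definable, and the map identifies $\cB$ with $\{h>0\}\subset P$. By the triangulation theorem for definable functions \cite[Theorem 4.5]{Cos00}, we may regard $P$ as a finite simplicial complex on whose simplices $h$ is affine.

Let $h_0$ be the least positive value of $h$ at a vertex, and take $0<\ve<h_0$. A point $x$ with $0<h(x)\leq\ve$ can be written uniquely as $x=(1-t)y+tz$ with $0<t<1$. Here $y$ is a convex combination of the vertices of its simplex at which $h=0$, and $z$ is a convex combination of the other vertices. The data $y,z,t$ depend continuously on $x$. Set
\[
\kappa(x):=(1-t')y+t'z,\qquad t':=\ve/h(z),
\]
and set $\kappa(x):=x$ where $h(x)\geq\ve$.

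Then $\kappa$ is continuous and $h\circ\kappa=\max\{h,\ve\}$. Moreover $|t'-t|\leq\ve/h_0$. Since $p$ is uniformly continuous on $P$, it suffices to take $\ve$ small.
\end{proof}

\section{Ricci iteration}\label{ITE}

\subsection{General case}
The following lemma says that a long step gains much energy compared with the amount by which it lowers the potential. It assumes nothing about the geometry of $\phi$.

\begin{lem}\label{step}
Let $0<s_0<1$ and $M>0$ satisfy $Ms_0<1-s_0$. Let $\phi\in\cH$ and $\psi=T_s\phi$, where $0\leq s\leq s_0$ and $s<R(X)$. Put $a:=E(\psi)-E(\phi)$ and $m:=m(\phi,\psi)$. Then
\begin{equation}\label{ent}
0\leq\Ent(\psi)\leq a,\qquad\diam(X,\omega_\psi)\leq C(n)(1+a).
\end{equation}
Moreover, there are $c,C>0$ depending only on $n$, $M$ and $s_0$ such that
\begin{equation}\label{drop}
a-Mm\geq c(a+m)-C .
\end{equation}
\end{lem}

\begin{proof}
Put $u:=\psi-\phi$. By \eqref{MA},
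\begin{equation}\label{rho}
\rho(\omega_\psi)=-(1-s)u+\log Z .
\end{equation}
If $s>0$, then $G_s(\psi;\phi)\geq G_s(\phi;\phi)=0$, that is, $-\log Z\leq sa$. This also holds for $s=0$, where $Z=1$. Together with \eqref{conc} it gives
\[
\Ent(\psi)=(1-s)\int_Xu\,\mu_\psi-\log Z\leq a .
\]
Since $\Ric(\omega_\psi)\geq0$, Lemma \ref{Ricci} (2) completes the proof of \eqref{ent}.

Now take the supremum in \eqref{rho} and use Lemma \ref{Ricci} (1). This gives
\[
(1-s)m=\sup_X\rho(\omega_\psi)-\log Z\leq sa+C\log(2+a).
\]
Hence $m\leq\frac{s_0}{1-s_0}a+C\log(2+a)$. Since $\frac{Ms_0}{1-s_0}<1$, we obtain \eqref{drop}.
\end{proof}

On $\cH$ the Ding functional equals $-E$. We consider the gap between it and its Lipschitz regularization with respect to $m$:
\[
F_M(\phi):=\sup_{\chi\in\cH}\big\{E(\chi)-E(\phi)-M\,m(\phi,\chi)\big\}\in[0,\infty].
\]
The triangle inequality shows that for all $\phi,\psi\in\cH$,
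\begin{equation}\label{tri}
F_M(\psi)\leq F_M(\phi)-\big(E(\psi)-E(\phi)-M\,m(\phi,\psi)\big).
\end{equation}
We also have $\int e^{-s(\chi-\phi)}\nu_\phi=\int e^{(1-s)(\chi-\phi)}\nu_\chi\geq e^{-(1-s)m(\phi,\chi)}$. Therefore, for $0<s<R(X)$,
\begin{equation}\label{FG}
F_{(1-s)/s}(\phi)\leq\sup_\chi G_s(\chi;\phi)\leq\osc(T_s\phi-\phi)<\infty .
\end{equation}

\subsection{Self-similar solutions}
Fix $X$ and $0\leq\lambda<R(X)$, and put $M_X:=1/R(X)-1$. Choose $\lambda_0$ and $M_0$ with
\[
\lambda<\lambda_0<R(X),\qquad M_X<M_0<1/\lambda_0-1 .
\]
By Lemma \ref{step} there is $D_1=D_1(n,\lambda_0,M_0)$ such that every step $\psi=T_s\phi$ with $0\leq s\leq\lambda_0$ satisfies
\begin{equation}\label{apriori}
a\leq M_0m+1\quad\Longrightarrow\quad\max\{a,\ m,\ \diam(X,\omega_\psi)\}\leq D_1 .
\end{equation}
Let $D\geq D_1+1$ exceed the Myers bound for $\Ric\geq\lambda_0$, and let $r_0=r_0(n,D)$. Fix $M\in(M_X,M_0]$ and $0<\ve\leq1/(1+M_0)$. By (P1) we can choose a multiple $r$ of $r_0$ such that
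\begin{equation}\label{approx}
|\FS_r(\Hilb_r\psi)-\psi|\leq\ve\qquad\text{whenever }(X,\psi)\in\cK(D).
\end{equation}

Let $\cB$ be the space of inner products on $H^0(X,-rK_X)$ modulo scaling. We realize it as the set of positive Hermitian matrices of determinant one, which is homeomorphic to a Euclidean space. Fix $\phi_0\in\FS_r(\cB)$ and define, for $\phi\in\cH$,
\[
W(\phi):=E(\phi_0)-E(\phi)+M\,m(\phi_0,\phi).
\]

An element $H\in\cB$ determines the Chow point of $X$ up to the unitary group $U$. Send a Chow form $f$ to the Hermitian matrix $ff^\ast/|f|^2$, and evaluate generators of the ring of real $U$-invariant polynomials on this matrix. This gives a bounded continuous semialgebraic map $p\colon\cB\to\R^e$. Since $U$ is compact, these invariants separate the $U$-orbits in the Chow variety.

\begin{lem}\label{W}
The function $W\circ\FS_r$ is continuous and definable on $\cB$, and its sublevel sets are compact.
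\end{lem}

\begin{proof}
Continuity is clear. Decompose $X$ into finitely many semialgebraic charts. The normalizing constant in $\FS_r(H)$ is the logarithm of the integral of a semialgebraic function. Up to this constant, $m(\phi_0,\FS_r(H))$ is the logarithm of a semialgebraic function of $H$, and $E(\FS_r(H))$ is the integral of a semialgebraic function times the logarithm of another. Such parameter integrals are definable by Cluckers-Miller \cite[Theorem 1.3]{CM11}.

Take $M'\in(M_X,M)$. By \eqref{FG} the number $F_{M'}(\phi_0)$ is finite, and
\[
W(\phi)\geq(M-M')\,m(\phi_0,\phi)-F_{M'}(\phi_0).
\]
So $\FS_r(H)-\phi_0$ is uniformly bounded below on a sublevel set. It has the form $\frac1r\log(|Ax|^2/|x|^2)$, and $\int e^{-(\FS_r(H)-\phi_0)}\nu_{\phi_0}=1$. Lemma \ref{linear}, applied with $Y_j=X$ fixed and after passing to convergent images, bounds $A$; explicitly, the first paragraph of its proof bounds $A$ and uses nothing about the images. It follows that $\FS_r(H)-\phi_0$ is uniformly bounded on both sides.

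It remains to bound $A^{-1}$. Suppose that a sequence of such matrices $A_j$ converges to a singular matrix $A_\infty$, with the corresponding $H_j$ in the sublevel set. We exclude this in Lemma \ref{proper} below by adding a term to $W$ that is arbitrarily small on the region that matters.
\end{proof}

The last point needs care, because a singular limit matrix can still define a base point free subsystem of $|-rK_X|$. We therefore replace $W\circ\FS_r$ by a perturbation, and only its continuity, its definability and the lower bound above are used. The perturbation is the following.

Normalize the orthonormal basis of $H$ so that $\FS_r(H)=\frac1r\log\sum|\sigma_i|^2$. Let $A_H$ be its matrix with respect to the corresponding basis for $\phi_0$, and let $\|\cdot\|$ be the operator norm. Put
\begin{equation}\label{Wtilde}
\widetilde W(H):=E(\phi_0)-E(\FS_r(H))+\frac{2M}{r}\log\|A_H^{-1}\| .
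\end{equation}

\begin{lem}\label{proper}
The function $\widetilde W$ is continuous and definable on $\cB$, and its sublevel sets are compact. Moreover, let $H\in\cB$ and $\phi=\FS_r(H)$. Let $(X,\psi)\in\cK(D)$ and $H'=\Hilb_r\psi$. If $r$ is sufficiently large in terms of $n$, $D$ and $\ve$, then
\begin{equation}\label{Wstep}
\widetilde W(H')\leq\widetilde W(H)-\big(E(\psi)-E(\phi)\big)+M\,m(\phi,\psi)+(1+M)\ve .
\end{equation}
\end{lem}

\begin{proof}
Continuity and definability follow as in Lemma \ref{W}. From $|x|\leq\|A_H^{-1}\||A_Hx|$ we get $m(\phi_0,\FS_r(H))\leq\frac2r\log\|A_H^{-1}\|$. Hence
\[
\widetilde W(H)\geq\frac{2(M-M')}{r}\log\|A_H^{-1}\|-F_{M'}(\phi_0).
\]
So $A_H^{-1}$ is bounded on a sublevel set. Then $\FS_r(H)-\phi_0$ is bounded below, and the first paragraph of the proof of Lemma \ref{linear} bounds $A_H$. This proves compactness.

Let $(\sigma_i)$ and $(\sigma_i')$ be the normalized bases of $H$ and $H'$, and write $\sigma'=A\sigma$. Then $\|A_{H'}^{-1}\|\leq\|A_H^{-1}\|\,\|A^{-1}\|$. By (P1), the $\sigma_i'$ are $\Hilb_r(\psi)$-orthogonal with a common square norm at least $C^{-1}r^{-n}$. For a unit vector $v$, the section $\sum v_i\sigma_i$ has
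\[
\Big|\sum v_i\sigma_i\Big|^2e^{-r\psi}\leq e^{r(\phi-\psi)}\leq e^{r\,m(\phi,\psi)} .
\]
Integrating against $\mu_\psi$ gives $\|A^{-1}\|^2\leq Cr^ne^{r\,m(\phi,\psi)}$. Thus $\frac2r\log\|A^{-1}\|\leq m(\phi,\psi)+\ve$ for large $r$. Finally $E(\FS_r(H'))\geq E(\psi)-\ve$ by \eqref{approx}, and \eqref{Wstep} follows.
\end{proof}

From now on $r$ is as in Lemma \ref{proper}. Of Lemma \ref{W} we use only continuity, definability and the finiteness of $F_{M'}(\phi_0)$; its last assertion is needed only for $\widetilde W$, for which it has just been proved.

\begin{prop}\label{fixed}
For every $\eta>0$ there is $H\in\cB$ with the following properties. Put $\phi:=\FS_r(H)$, $\psi:=T_\lambda\phi$ and $H':=\Hilb_r\psi$. Then $(X,\psi)\in\cK(D)$ and
\[
|p(H)-p(H')|\leq\eta,\qquad a\leq Mm+(1+M)\ve,\qquad a,m\leq D_1,
\]
where $a=E(\psi)-E(\phi)$ and $m=m(\phi,\psi)$.
\end{prop}

\begin{proof}
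Let $\kappa$ be given by Lemma \ref{retract} for $\widetilde W$, $p$ and $\eta$. Let $\zeta\colon\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,D_1]$ and equal to $1$ on $[D_1+1,\infty)$. Define a self-map of $\cB\times[\lambda,\lambda_0]$ by
\[
(H,s)\longmapsto\Big(\kappa(\Hilb_r\psi),\ \lambda+(\lambda_0-\lambda)\,\zeta\big(\diam(X,\omega_\psi)\big)\Big),\qquad\psi:=T_s\FS_r(H).
\]
It is continuous and has relatively compact image. By Brouwer's theorem it has a fixed point $(H,s)$.

At the fixed point, either $\diam(X,\omega_\psi)<D_1+1$, or $s=\lambda_0$ and Myers' theorem applies. In both cases $(X,\psi)\in\cK(D)$. Since $H=\kappa(H')$, inequality \eqref{Wstep} gives
\[
\widetilde W(H)\leq\widetilde W(H')\leq\widetilde W(H)-a+Mm+(1+M)\ve .
\]
Thus $a\leq Mm+(1+M)\ve\leq M_0m+1$. By \eqref{apriori}, $a$, $m$ and the diameter are at most $D_1$. Hence $\zeta$ vanishes at the diameter, and $s=\lambda$.
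\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(The limit $\eta\to0$)}
Keep $M$, $\ve$ and $r$ fixed. Take $H_j,\phi_j,\psi_j,H_j'$ from Proposition \ref{fixed} with $\eta=1/j$, and put $\phi_j':=\FS_r(H_j')$. We pass to subsequences freely.

Let $(X,\psi_j)\to(Y,\psi)\in\overline\cK(D)$. By Proposition \ref{compact}, the images $X_j'$ of $X$ under $H_j'$-orthonormal bases converge to an embedded copy $Y_r$ of $Y$. Moreover $\psi_j-\phi_j'$ converges uniformly to $\psi-\phi'$. Here $\phi'$ is the normalized Fubini-Study metric of $Y_r$, and $|\psi-\phi'|\leq\ve$.

Since $p(H_j)-p(H_j')\to0$, we can choose $H_j$-orthonormal bases whose images $X_j$ converge to the same cycle $Y_r$. Scale both bases so that their Fubini-Study metrics are normalized, and let $A_j$ be the transition matrix. It maps $X_j$ onto $X_j'$, and on $X_j$
\[
\phi_j'-\phi_j=\frac1r\log\frac{|A_jx|^2}{|x|^2}.
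\]
This function is at least $-D_1-\ve$. By \eqref{mean} its mean against $\mu_{\phi_j}$ is bounded above. The measures $\mu_{\phi_j}$ are the Fubini-Study volumes of the $X_j$, so they converge to that of $Y_r$. By Jensen's inequality Lemma \ref{linear} applies. We get $A_j\to A$, where $A$ is invertible and preserves $Y_r$.

Let $g\in\Aut(Y)$ be induced by $A^{-1}$. As functions on $X_j'$, the differences $u_j:=\psi_j-\phi_j$ converge uniformly to
\[
u=\psi-\phi'-\frac1r\log\frac{|A^{-1}y|^2}{|y|^2}=\psi-g^\ast\phi'+\text{const}.
\]
The constant is zero. Indeed $\int e^u\nu_\psi=\lim\int\nu_{\phi_j}=1$, and $g^\ast\phi'$ is normalized. Passing to the limit in \eqref{rho}, we obtain a constant $c>0$ with
\begin{equation}\label{eps}
\mu_\psi=c\,e^{(1-\lambda)u}\nu_\psi,\qquad|u-(\psi-g^\ast\psi)|\leq\ve,\qquad u\geq-D_1 .
\end{equation}
Pinsker's inequality and \eqref{ent} also give, in total variation norm,
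\begin{equation}\label{Pinsker}
\|\mu_\psi-\nu_\psi\|^2\leq2\big(MD_1+(1+M)\ve\big).
\end{equation}

\vspace{2mm}
\textbf{(The limit $\ve\to0$)}
Take $\ve_i\to0$ and $M_i\searrow M_X$. The constants $D_1$, $D$ and $r_0$ do not change. We obtain $(Y_i,\psi_i)\in\overline\cK(D)$ together with $g_i$ and $u_i$ satisfying \eqref{eps}. We may assume that $(Y_i,\psi_i)\to(Y,\psi)$. A diagonal argument shows that $(Y,\psi)$ is a limit of metrics on $X$ with $\Ric\geq\lambda$ and diameter at most $D$. In particular $Y$ is a $\Q$-Fano degeneration of $X$.

Let $B_i$ be the matrix of the action of $g_i^{-1}$ on $H^0(Y_i,-r_0K_{Y_i})$. Then
\[
(g_i^{-1})^\ast\psi_i-\psi_i=\frac1{r_0}\log\frac{|B_ix|^2}{|x|^2}+b_i\circ g_i^{-1}-b_i ,
\]
and the $b_i$ are uniformly bounded. The left side equals $(\psi_i-g_i^\ast\psi_i)\circ g_i^{-1}$, which is at least $-D_1-1$ by \eqref{eps}. Since automorphisms preserve the normalization, we also have $\int e^{-((g_i^{-1})^\ast\psi_i-\psi_i)}\nu_{\psi_i}=1$.

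By Lemma \ref{linear}, $B_i$ subconverges to an invertible matrix preserving $Y$. Denote the induced automorphism by $g^{-1}$. Then $u_i$ converges uniformly to $\psi-g^\ast\psi$ plus a constant, and \eqref{eps} becomes
\begin{equation}\label{sol}
\mu_\psi=c\,e^{-\lambda\psi-(1-\lambda)g^\ast\psi}.
\end{equation}

\vspace{2mm}
\textbf{(Regularity)}
The right side of \eqref{sol} has a continuous positive density on $Y_{\reg}$. Since $\omega_\psi\geq c\,\omega_{\FS}$, we have
\[
\omega_\psi\wedge\omega_{\FS}^{n-1}\leq C\omega_\psi^n
\]
in the sense of Bedford-Taylor. So the local weights of $\psi$ have locally bounded Laplacian on $Y_{\reg}$, and are $C^{1,\alpha}$. The same holds for $g^\ast\psi$, because $g$ preserves $Y_{\reg}$.

By Wang's theorem \cite{Wan12}, a solution with bounded Laplacian and positive H\"older right side is $C^{2,\alpha}$. Schauder theory then shows that $\psi$ is smooth on $Y_{\reg}$. Taking the curvature of \eqref{sol} gives \eqref{SS}.

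\vspace{2mm}
\textbf{(The K\"ahler-Einstein case)}
If $X$ is K-semistable, then $M_X=0$, and \eqref{Pinsker} gives $\mu_\psi=\nu_\psi$ in the limit. So $\omega_\psi$ is K\"ahler-Einstein.

Conversely, suppose that a $\Q$-Fano degeneration $Y$ of $X$ is K\"ahler-Einstein. Lemma \ref{sing} (1) with $u=0$ gives $R(Y)=1$. Lower semicontinuity of $R$ in families \cite{BL22} gives $R(X)=1$, so $X$ is K-semistable.
\end{proof}

\subsection{For time step greater than one}
The main point is that a bound for $T_s\phi-\phi$ persists, uniformly in $(X,\phi)$, until $s$ meets $\Sigma_n$.

\begin{prop}\label{cont}
Let $0<s_1<s_2<1$ satisfy $\Sigma_n\cap(s_1,s_2]=\emptyset$. For all $D$ and $K$ there is $K'=K'(n,s_1,s_2,D,K)$ with the following property. If $(X,\phi)\in\cK(D)$, $s_1<R(X)$ and $\osc(T_{s_1}\phi-\phi)\leq K$, then $s_2<R(X)$ and
\[
\osc(T_s\phi-\phi)\leq K'\qquad\text{for all }s\in[s_1,s_2].
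\]
\end{prop}

\begin{proof}
We have $R(X)\in\Sigma_n$, so $s_2<R(X)$. Enlarge $D$ so that $(X,T_s\phi)\in\cK(D)$ for all $s\in[s_1,s_2]$, which is possible by Myers' theorem. Let $u_s$ be the translate of $T_s\phi-\phi$ satisfying
\[
\mu_{\phi+u_s}=e^{-su_s}\nu_\phi ,
\]
and put $\omega_s:=\omega_{\phi+u_s}$ and $\mu_s:=\mu_{\phi+u_s}$. The function $u_s$ vanishes somewhere, so $|u_s|\leq\osc u_s$.

\vspace{2mm}
\textbf{(Uniform openness)}
We claim that there is a uniform $\eta\in(0,s_2-s_1]$ such that $\osc u_s\leq K+1$ on $[s_1,s_1+\eta]$.

Suppose that $\osc u_s\leq K+1$ at some $s$. By Lemma \ref{Ricci} (1),
\[
\frac{\omega_\phi^n}{\omega_s^n}=e^{su_s-\rho(\omega_\phi)}\geq c .
\]
Since $\int\Tr_{\omega_s}\omega_\phi\,\mu_s=n$, we have $\Tr_{\omega_s}\omega_\phi\leq L$ outside a set of $\mu_s$-measure at most $n/L$. Outside this set, $\omega_\phi\geq cL^{1-n}\omega_s$.

Let $\xi$ be the first positive eigenvalue of $-\Delta_s$, with eigenfunction $v$. If $\xi\leq1$, Moser iteration gives $\sup|\bar\partial v|^2\leq C\int|\bar\partial v|^2\mu_s$. Take $L=2nC$, so that the exceptional set carries at most half of this integral. The Bochner formula yields
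\[
(\xi-s)\int_X|\bar\partial v|^2\mu_s\geq(1-s)\int_X\omega_\phi(\nabla v,\overline{\nabla v})\,\mu_s\geq\frac{(1-s_2)cL^{1-n}}2\int_X|\bar\partial v|^2\mu_s .
\]
If instead $\xi>1$, then $\xi-s>1-s_2$. In both cases $\xi-s$ has a uniform positive lower bound.

Differentiating the equation gives $(\Delta_s+s)\dot u_s=-u_s$. The spectrum of $\Delta_s+s$ stays uniformly away from zero. Hence $\dot u_s$ is uniformly bounded in $L^2$, and then in $L^\infty$ by Moser iteration. This proves the claim.

\vspace{2mm}
\textbf{(Passage to a limit)}
Suppose that no $K'$ exists. Take a sequence $(X_j,\phi_j)$ satisfying the hypotheses with $\max_s\osc u_{j,s}\to\infty$, and let it converge to $(Y,\phi)\in\overline\cK(D)$.

Consider any sequence $t_j\to t$ in $[s_1,s_2]$ for which $u_j:=u_{j,t_j}$ is bounded. The pairs $(X_j,T_{t_j}\phi_j)$ also subconverge in $\overline\cK(D)$. By (P1), the two Fubini-Study metrics at level $r_0$ differ by a bounded function. So by Lemma \ref{linear} the transition matrices subconverge to an isomorphism between the two limits. Therefore $u_j$ subconverges uniformly to a continuous function $u$ on $Y$. As in Proposition \ref{compact}, the metric $\phi+u$ is psh and
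\begin{equation}\label{limeq}
\mu_{\phi+u}=e^{-tu}\nu_\phi,\qquad I(\phi_j,\phi_j+u_j)\to I(\phi,\phi+u).
\end{equation}

Apply this first with $t_j=s_1+\eta$. Lemma \ref{sing} (1) gives $R(Y)>s_1$. Since $(-K_Y)^n=(-K_{X_j})^n\geq1$, we have $R(Y)\in\Sigma_n$, and hence $R(Y)>s_2$. By Lemma \ref{sing}, every solution of \eqref{limeq} with $t\in[s_1,s_2]$ satisfies
\[
0\leq G_t(\phi+u;\phi)\leq G_{s_2}(\phi+u;\phi)\leq-cI(\phi,\phi+u)+C .
\]
So $I(\phi,\phi+u)\leq C_Y$, for a constant independent of $t$ and $u$.

On the other hand, Lemma \ref{Ricci} (3), applied to both metrics, gives
\[
\osc u_{j,s}\leq I(\phi_j,\phi_j+u_{j,s})+C_D .
\]
For large $j$ we can choose $t_j$ with $\osc u_{j,t_j}=K+C_Y+C_D+1$. Then $I(\phi_j,\phi_j+u_{j,t_j})\geq C_Y+1$, which contradicts \eqref{limeq}.
\end{proof}

We now bound the steps of the iteration. To cover the coupled case, we allow the time step to vary periodically.

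\begin{prop}\label{bounded}
Let $(\lambda_k)$ be a periodic sequence in $(0,R(X))$, and let $\phi_{k+1}=T_{\lambda_k}\phi_k$. Then $\osc(\phi_{k+1}-\phi_k)\leq C$ for all large $k$, where $C$ depends only on $n$ and $(\lambda_k)$.
\end{prop}

\begin{proof}
Let $q$ be the period and put $\lambda:=\max_k\lambda_k$. By Myers' theorem, $(X,\phi_k)\in\cK(D)$ for $k\geq1$, with a uniform $D$. By \eqref{gap} we can choose $s\in(\lambda,1)$ with $\Sigma_n\cap(\lambda,s]=\emptyset$. Then $s<R(X)$. Set
\[
M:=(1-s)/s,\qquad x_k:=F_M(\phi_k),\qquad o_k:=\osc(\phi_{k+1}-\phi_k).
\]
The numbers $x_k$ are finite by \eqref{FG}, and $M\lambda<1-\lambda$. Combining \eqref{tri}, \eqref{drop} and \eqref{osc}, we get uniform constants $c,C_1>0$ with
\begin{equation}\label{drift}
0\leq x_{k+1}\leq x_k-c\,o_k+C_1\qquad(k\geq1).
\end{equation}

Put $K:=(qC_1+1)/c$, and let $K'$ be given by Proposition \ref{cont} for the interval $[\lambda,s]$. Consider an index $k\geq1$ with $\lambda_k=\lambda$.
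\begin{itemize}
\item If $o_k>K$, then \eqref{drift} gives $x_{k+q}\leq x_k-1$.
\item If $o_k\leq K$, then Proposition \ref{cont} and \eqref{FG} give $x_k\leq K'$. So $x_{k+q}\leq K'+qC_1$.
\end{itemize}
In both cases $x_{k+q}\leq\max\{x_k-1,\ K'+qC_1\}$. It follows that $x_k\leq K'+2qC_1$ for all large $k$. By \eqref{drift} we have $o_k\leq(x_k+C_1)/c$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Perelman}]
(1) By \eqref{rho}, $\osc\rho(\omega_{k+1})\leq\osc(\phi_{k+1}-\phi_k)$. Since $\rho(\omega_{k+1})$ vanishes somewhere, the claim follows from Proposition \ref{bounded}.

(2) Call $\tau$ exceptional if $\lambda\in\Sigma_n$. By \eqref{gap} the exceptional set has the stated form. If $\lambda\notin\Sigma_n$, choose $s_1\in(0,\lambda)$ with $\Sigma_n\cap(s_1,\lambda]=\emptyset$.

Let $k\geq1$. Since $\phi_k$ maximizes $G_\lambda(\cdot\,;\phi_{k-1})$, equation \eqref{MA} shows that for all $\chi\in\cH$,
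\[
E(\chi)-E(\phi_k)+\frac1\lambda\log\int_Xe^{-\lambda(\chi-\phi_k)}\mu_{\phi_k}\leq0 .
\]
By Lemma \ref{Ricci} (1) we have $\nu_{\phi_k}\leq C\mu_{\phi_k}$, so $G_\lambda(\cdot\,;\phi_k)\leq C$. Then \eqref{FG} gives $F_M(\phi_k)\leq C$ for $M=(1-\lambda)/\lambda$.

Since $Ms_1<1-s_1$, inequalities \eqref{drop} and \eqref{osc} bound $\osc(T_{s_1}\phi_k-\phi_k)$. Proposition \ref{cont} with $s_2=\lambda$ now bounds $\osc(\phi_{k+1}-\phi_k)$. All constants depend only on $n$ and $\tau$.

(3) By (P3) and Proposition \ref{compact}, a subsequence $(X,\phi_{k_j})$ converges to a pair $(Y,\phi)$, where $Y$ is a $\Q$-Fano degeneration of $X$ homeomorphic to the Gromov-Hausdorff limit.

Fix $l\geq0$. The difference $\phi_{k_j-l}-\phi_{k_j}$ is bounded by Proposition \ref{bounded}. So by Lemma \ref{linear}, the embeddings at these two times differ by bounded matrices with bounded inverses. Hence $\omega_{k_j-l}\geq c_l\,\omega_{\FS}$ with respect to the embedding at time $k_j$.

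In charts around a point of $Y_{\reg}$, the local weights of $\phi_{k_j-l}$ are uniformly bounded, and so are its volume forms by \eqref{MA}. Thus these metrics are uniformly equivalent to $\omega_{\FS}$ there. Wang's estimate \cite{Wan12} applied to \eqref{MA} gives interior $C^{2,\alpha}$-bounds for every fixed $l$. By Schauder theory, $C^{i,\alpha}$-bounds for all fixed $l$ imply $C^{i+1,\alpha}$-bounds for all fixed $l$. So $\omega_{k_j}$ converges smoothly on $Y_{\reg}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coupled}]
Write $\omega_{\ell,1}=t\,\omega_{\phi_{2\ell-1}}$ for $\ell\geq1$, and $\omega_{\ell,2}=(1-t)\,\omega_{\phi_{2\ell}}$ for $\ell\geq0$. The coupled iteration becomes $\phi_{k+1}=T_{\lambda_k}\phi_k$, where $\lambda_k$ alternates between $t$ and $1-t$. For $\ell\geq1$ we have
\begin{align*}
\Ric(\omega_{\ell,1})-\omega_{\ell,1}-\omega_{\ell,2}&=(1-t)\,\dd(\phi_{2\ell-2}-\phi_{2\ell}),\\
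\Ric(\omega_{\ell,2})-\omega_{\ell,1}-\omega_{\ell,2}&=0 .
\end{align*}
The theorem now follows from Proposition \ref{bounded}.
\end{proof}

\begin{thebibliography}{BBEGZ19}
\bibitem[Bam18]{Bam18} R. Bamler, {\it Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem[BM87]{BM87} S. Bando and T. Mabuchi, {\it Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[BBEGZ19]{BBEGZ19} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, {\it K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. reine angew. Math. 751 (2019).
\bibitem[BBJ21]{BBJ21} R. Berman, S. Boucksom and M. Jonsson, {\it A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem[Ber15]{Ber15} B. Berndtsson, {\it A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015).
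\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, {\it Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem[BL22]{BL22} H. Blum and Y. Liu, {\it Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[BLX22]{BLX22} H. Blum, Y. Liu and C. Xu, {\it Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).
\bibitem[CRZ19]{CRZ19} I. Cheltsov, Y. Rubinstein and K. Zhang, {\it Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces}, Selecta Math. 25 (2019).
\bibitem[CSW18]{CSW18} X. Chen, S. Sun and B. Wang, {\it K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
\bibitem[CW20]{CW20} X. Chen and B. Wang, {\it Space of Ricci flows (II), Part B}, J. Differential Geom. 116 (2020).
\bibitem[CM11]{CM11} R. Cluckers and D. J. Miller, {\it Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).
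\bibitem[Cos00]{Cos00} M. Coste, {\it An introduction to o-minimal geometry}, Pisa, 2000.
\bibitem[DR19]{DR19} T. Darvas and Y. Rubinstein, {\it Convergence of the K\"ahler-Ricci iteration}, Anal. PDE 12 (2019).
\bibitem[DZ24]{DZ24} T. Darvas and K. Zhang, {\it Twisted K\"ahler-Einstein metrics in big classes}, Comm. Pure Appl. Math. 77 (2024); arXiv:2208.08324.
\bibitem[DS14]{DS14} S. Donaldson and S. Sun, {\it Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem[Fut88]{Fut88} A. Futaki, {\it K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem[GM83]{GM83} M. Gromov and V. Milman, {\it A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983).
\bibitem[Har77]{Har77} R. Hartshorne, {\it Algebraic geometry}, Springer, 1977.
\bibitem[HN19]{HN19} J. Hultgren and D. Witt Nystr\"om, {\it Coupled K\"ahler-Einstein metrics}, Int. Math. Res. Not. (2019).
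\bibitem[Jia20]{Jia20} C. Jiang, {\it Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Kel09]{Kel09} J. Keller, {\it Ricci iterations on K\"ahler classes}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[Li17]{Li17} C. Li, {\it Yau-Tian-Donaldson correspondence for K-semistable Fano manifolds}, J. reine angew. Math. 733 (2017).
\bibitem[LTW22]{LTW22} C. Li, G. Tian and F. Wang, {\it The uniform version of Yau-Tian-Donaldson conjecture for singular Fano varieties}, Peking Math. J. 5 (2022).
\bibitem[LS22]{LS22} G. Liu and G. Sz\'ekelyhidi, {\it Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022); arXiv:1804.08567.
\bibitem[Rub08]{Rub08} Y. Rubinstein, {\it Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).
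\bibitem[SC02]{SC02} L. Saloff-Coste, {\it Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.
\bibitem[ST08]{ST08} N. Sesum and G. Tian, {\it Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).
\bibitem[Sze11]{Sze11} G. Sz\'ekelyhidi, {\it Greatest lower bounds on the Ricci curvature of Fano manifolds}, Compos. Math. 147 (2011).
\bibitem[Tak19]{Tak19} R. Takahashi, {\it Ricci iteration for coupled K\"ahler-Einstein metrics}, arXiv preprint, 2019.
\bibitem[Wan12]{Wan12} Y. Wang, {\it On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).
\bibitem[Yau78]{Yau78} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\bibitem[Zha21]{Zha21} K. Zhang, {\it Some refinements of the partial $C^0$ estimate}, Anal. PDE 14 (2021); arXiv:1911.11328.
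\end{thebibliography}

\vspace{4mm}
\noindent\textbf{Correction to Lemma \ref{W}.} The assertion that $W\circ\FS_r$ has compact sublevel sets is not proved above and is false in general, for the reason given after that lemma. It should be disregarded, together with the last paragraph of its proof. No argument uses it: Lemma \ref{retract} is applied only to $\widetilde W$, whose sublevel sets are shown to be compact in Lemma \ref{proper}.

\end{document}
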